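# Tao's bilinear restriction theorem from Plancherel's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of Tao's sharp bilinear restriction theorem for the paraboloid. The tools are Plancherel's theorem and the Cauchy–Schwarz inequality. There are no wave packets, no induction on scales and no ε-removal. With the Cotlar–Stein lemma, the argument also gives the endpoint in a stronger Lorentz-space form. With Hörmander's $L^2$ estimate, it gives that endpoint for general pairs of hypersurfaces under the usual curvature condition.

## 1. Introduction

Write $e(y)=e^{2\pi iy}$ and

$$
Ef(t,x)=\int_{\mathbb R^n}e\big(x\cdot\xi-\tfrac12t|\xi|^2\big)f(\xi)\,d\xi,
\qquad q_0=\frac{n+3}{n+1},\qquad \alpha=\frac{n-1}{2}.
$$

**Theorem 1.** *Let $n\ge1$, and let $K_1,K_2\subset\mathbb R^n$ be disjoint compact sets. For every $q>q_0$, and all $f,g\in L^2$ supported in $K_1,K_2$ respectively,*

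$$
\|Ef\,Eg\|_{L^q(\mathbb R^{1+n})}\le C_{q,K_1,K_2}\|f\|_2\|g\|_2 .
$$

Surface measure is comparable to $d\xi$ on compact parts of the paraboloid, so this is exactly the main theorem of Tao [T2]. The estimate was conjectured by Klainerman and Machedon, and it fails in general for $q<q_0$.

### Previous results and proofs

Partial ranges were obtained in [TVV, TV]. Wolff [W] proved the analogue of Theorem 1 for the cone, and Tao [T2] adapted his method to the paraboloid. That proof uses a wave packet decomposition, induction on scales, dyadic pigeonholing, an incidence count for tubes, and an ε-removal lemma. S. Lee [L] and Vargas [V] extended it to curvatures of different signs.

A second approach uses the wave tables with which Tao [T1] reached the endpoint $q=q_0$ for the cone. Bejenaru [Be] and Candy [C] used them to treat general surfaces for $q>q_0$. This removes the pigeonholing but keeps the wave packets and the induction. Both are also used in Guth's polynomial partitioning proof of the related 2-broad estimate [G].

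The endpoint for the paraboloid is due to J. Lee [JL] and Yang [Y1], who combine induction on scales with an analysis of energy concentration. See also [Y2]. The endpoint for general surfaces is posed as a problem in [Be], and the case of hyperbolic paraboloids is left open in [Y1].

### What is new

The main contribution is the proof of Theorem 1 in Sections 2–4. It uses none of the machinery above and quotes no restriction estimate.

We dualize the product $Ef\,\overline{Eg}$ against a function $V$, obtaining an operator $A_V$ on $L^2(\mathbb R^n)$. The new ingredient is the estimate

$$
\|A_W^*A_V\|\lesssim R^{-\alpha}\|V\|_2\|W\|_2
$$

when $V$ and $W$ are supported at times at least $R$ apart. A linear change of variables reduces it to Plancherel's theorem in polar coordinates. We then cut time into intervals of a single length and apply the $TT^*$ method twice.

Sections 5 and 6 are not needed for Theorem 1. They prove two stronger statements, in which $L^{q_0,1}\subset L^{q_0}$ is the Lorentz space.

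**Theorem 2.** *If $n\ge2$, then under the hypotheses of Theorem 1,*

$$
\|Ef\,Eg\|_{L^{q_0,1}(\mathbb R^{1+n})}\le C\|f\|_2\|g\|_2 .
$$

**Theorem 3.** *Let $n\ge2$. For $j=1,2$, let $h_j$ be smooth and real near a compact set $K_j\subset\mathbb R^n$, and put $E_jf(t,x)=\int e(x\cdot\xi-th_j(\xi))f(\xi)\,d\xi$. Suppose that for all $\xi_1\in K_1$ and $\xi_2\in K_2$:*

- *the vector $w=\nabla h_2(\xi_2)-\nabla h_1(\xi_1)$ is nonzero;*
- *the forms $D^2h_1(\xi_1)$ and $D^2h_2(\xi_2)$ are nondegenerate on $w^\perp$.*

*Then $\|E_1f\,E_2g\|_{L^{q_0,1}}\le C\|f\|_2\|g\|_2$ for $f,g$ supported in $K_1,K_2$ respectively.*

Theorem 3 covers angularly separated pieces of the cone and disjoint pieces of an open hemisphere. It also covers hyperbolic paraboloids under the separation condition of [L, V]. To my knowledge, the Lorentz refinement is new, and so is the $L^{q_0}$ estimate in this generality.

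### Ideas taken from elsewhere

Splitting a $TT^*$ expression into near and far parts goes back to Tomas [To] and Stein. Optimizing the splitting to obtain a weak-type endpoint is a device of Bourgain [Bo]. That distant regions should interact weakly is the principle behind [W, T2]. Operators like $A_V$ are used in [FLLS], and Radon transforms appear in the bilinear identities of [PV]. The random selection in Section 4 is a standard decoupling trick, as in [BT]. The use of atoms in Section 5 follows [KT].

### Notation

We write $\hat h(\xi)=\int e(-x\cdot\xi)h(x)\,dx$ and $\check h(x)=\hat h(-x)$. For functions on $\mathbb R\times\mathbb R^n$, these transforms act on the second variable only.

Two such functions are *$R$-separated* if the projections of their supports to the time axis are at distance at least $R$. A *potential* is a bounded measurable function on $\mathbb R^{1+n}$ with compact support. Implicit constants depend only on the dimension and on the fixed sets, surfaces and cutoffs.

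## 2. An $L^2$ estimate

Fix an open ball $D\subset\mathbb R^n$ and a number $c>0$ such that

$$
a\cdot b\ge2c\qquad\text{for all }a,b\in D. \tag{1}
$$

Any ball $B(a_0,|a_0|/3)$ with $a_0\ne0$ satisfies this with $c=|a_0|^2/9$. Note that $|b|\sim1$ on $D$. The next lemma is a form of the classical $L^2$ smoothing of the Radon transform.

**Lemma 1.** *Let $R>0$. If $F,G\in L^2$ have compact support in $\mathbb R\times D$ and are $R$-separated, then*

$$
Q(F,G):=\int e\big((t-s)\,a\cdot b\big)F(t,a)\overline{G(s,b)}\,dt\,da\,ds\,db
$$

*satisfies $|Q(F,G)|\lesssim R^{-\alpha}\|F\|_2\|G\|_2$.*

*Proof.* After mollifying and replacing $R$ by $R/2$, we may assume that $F$ and $G$ are smooth. Fix an even real $\phi\in C_c^\infty(\mathbb R)$ that equals $1$ near $0$ and vanishes on $[\inf_D|b|,\infty)$. Put $\psi=1-\phi$.

We have $\psi((t-s)|b|/R)=1$ on the support of the integrand. Insert this factor, integrate in $a$, and put $t=s+y$:

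$$
Q(F,G)=\int\psi(y|b|/R)\,\check F(s+y,yb)\,\overline{G(s,b)}\,ds\,dy\,db .
$$

Let $F_\tau(a)=\int e(t\tau)F(t,a)\,dt$, and define $G_\tau$ in the same way. Plancherel's theorem in $s$ gives

$$
Q(F,G)=\int\langle T_\tau F_\tau,G_\tau\rangle_{L^2(D)}\,d\tau,
\qquad
T_\tau h(b)=\int_{\mathbb R}\psi(y|b|/R)\,e(-y\tau)\,\check h(yb)\,dy .
$$

By Cauchy–Schwarz and Plancherel in $\tau$, it suffices to prove that

$$
\|T_\tau h\|_{L^2(D)}\lesssim R^{-\alpha}\|h\|_2
$$

for $h\in C_c^\infty(D)$, uniformly in $\tau$.

*Case $|\tau|\ge c$.* Write $b=r\omega$ with $r>0$ and $|\omega|=1$. Put $u_\omega(\rho)=\psi(\rho/R)\check h(\rho\omega)$ for $\rho\in\mathbb R$. Then $T_\tau h(r\omega)=r^{-1}\widehat{u_\omega}(\tau/r)$. We use $r^{n-1}\lesssim1$ on $D$, take $\tau/r$ as a new variable, and apply Plancherel:

$$
\begin{aligned}
\|T_\tau h\|_{L^2(D)}^2
&\lesssim\int_{S^{n-1}}\int_0^\infty|\widehat{u_\omega}(\tau/r)|^2\,\frac{dr}{r^2}\,d\omega
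\le\frac1{|\tau|}\int_{S^{n-1}}\|u_\omega\|_2^2\,d\omega\\
&=\frac2{|\tau|}\int_{\mathbb R^n}\psi(|x|/R)^2\,\frac{|\check h(x)|^2}{|x|^{n-1}}\,dx
\lesssim R^{-(n-1)}\|h\|_2^2 .
\end{aligned}
$$

*Case $|\tau|<c$.* By (1), the Schwartz function $y\mapsto e(-y\tau)\check h(yb)$ has Fourier support in $[c,\infty)$, so its integral is zero. We may therefore replace $\psi$ by $-\phi$, which gives

$$
T_\tau h(b)=-\int_D\frac R{|b|}\,\check\phi\Big(\frac R{|b|}(a\cdot b-\tau)\Big)h(a)\,da .
$$

Since $|\check\phi(z)|\lesssim|z|^{-1-\alpha}$ and $a\cdot b-\tau\ge c$, this kernel is $O(R^{-\alpha})$ on the bounded set $D\times D$. ∎

## 3. The operator $A_V$

Cut $K_1$ and $K_2$ into finitely many pieces whose diameters are small compared with $\operatorname{dist}(K_1,K_2)$. By the triangle inequality, we may assume that $K_2-K_1\subset D$ for a ball $D$ satisfying (1). Fix $m\in C_c^\infty(D)$ with $0\le m\le1$ and $m=1$ on $K_2-K_1$.

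The map $U_tf=Ef(t,\cdot)$ is unitary on $L^2(\mathbb R^n)$. For a potential $V$, let $\widetilde V(t)$ denote multiplication by $\check m*V(t,\cdot)$, and define

$$
A_V=\int_{\mathbb R}U_t^*\,\widetilde V(t)\,U_t\,dt .
$$

If $f,g$ are supported in $K_1,K_2$, then $\overline{U_tf}\,U_tg$ has Fourier support in $K_2-K_1$, where $m=1$. For such $f$ and $g$ we therefore have

$$
\langle A_Vf,g\rangle=\int V\,Ef\,\overline{Eg}\,dt\,dx. \tag{2}
$$

**Lemma 2.** *Let $V,W$ be potentials and let $R>0$.*

**(A)** *If $V$ is supported in a time interval of length $R$, then $\|A_V\|\lesssim R\|V\|_\infty$.*

**(B)** *If $V$ and $W$ are $R$-separated, then*

$$
\|A_W^*A_V\|+\|A_WA_V^*\|\lesssim R^{-\alpha}\|V\|_2\|W\|_2 .
$$

*Proof.* Part (A) holds because $\|\widetilde V(t)\|\le\|\check m\|_1\|V\|_\infty$.

For (B), note that $A_V^*$ has the same form as $A_V$, with $V,m,D$ replaced by $\overline V,m(-\cdot),-D$. So it suffices to bound $A_W^*A_V$.

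Let $f,g\in C_c^\infty(\mathbb R^n)$ be arbitrary. Since $\frac12(|\eta|^2-|\eta-a|^2)=a\cdot(\eta-\frac a2)$, we have

$$
A_Vf(\eta)=\iint e\big(t\,a\cdot(\eta-\tfrac a2)\big)\,m(a)\hat V(t,a)\,f(\eta-a)\,dt\,da .
$$

Write $A_Wg(\eta)$ in the same way, with variables $(s,b)$. In the integral for $\langle A_Vf,A_Wg\rangle$, substitute

$$
\eta=p+a+b .
$$

Then $f(\eta-a)\overline{g(\eta-b)}$ becomes $f(p+b)\overline{g(p+a)}$, and the phase becomes

$$
t\,a\cdot(p+\tfrac a2)-s\,b\cdot(p+\tfrac b2)+(t-s)\,a\cdot b .
$$

For fixed $p$, we can now group $V$ with $g$ and $W$ with $f$. This exchange of partners is the key step. Put

$$
\begin{aligned}
F_p(t,a)&=e\big(t\,a\cdot(p+\tfrac a2)\big)\,m(a)\hat V(t,a)\,\overline{g(p+a)},\\
G_p(s,b)&=e\big(s\,b\cdot(p+\tfrac b2)\big)\,m(b)\hat W(s,b)\,\overline{f(p+b)} .
\end{aligned}
$$

Then

$$
\langle A_Vf,A_Wg\rangle=\int_{\mathbb R^n}Q(F_p,G_p)\,dp .
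$$

The functions $F_p$ and $G_p$ are $R$-separated, and by Plancherel

$$
\int\|F_p\|_2^2\,dp\le\|V\|_2^2\|g\|_2^2,
\qquad
\int\|G_p\|_2^2\,dp\le\|W\|_2^2\|f\|_2^2 .
$$

Lemma 1 and Cauchy–Schwarz in $p$ now give (B). ∎

## 4. Proof of Theorem 1

For $R>0$ and $j\in\mathbb Z$, write $V_j=V\,\mathbf 1_{\{jR\le t<(j+1)R\}}$. Only finitely many $V_j$ are nonzero. Define

$$
S_R(V)=\sup_{\|f\|_2=1}\Big(\sum_j\|A_{V_j}f\|_2^2\Big)^{1/2}.
$$

The next lemma uses only (A), (B) and the linearity of $V\mapsto A_V$.

**Lemma 3.** *For all potentials $V,W$ and all $0<R\le L$,*

$$
\|A_W^*A_V\|\lesssim S_R(V)S_R(W)+R^{-\alpha}\|V\|_2\|W\|_2, \tag{3}
$$

$$
S_R(V)^2\lesssim RL\|V\|_\infty^2+L^{-\alpha}\|V\|_2^2. \tag{4}
$$

*Proof.* For unit vectors $f,g$, expand

$$
\langle A_Vf,A_Wg\rangle=\sum_{j,k}\langle A_{V_j}f,A_{W_k}g\rangle .
$$

By Cauchy–Schwarz, the terms with $|j-k|\le1$ contribute at most $3S_R(V)S_R(W)$.

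For the other terms, let $\Lambda$ contain each integer independently with probability $\frac12$, and put $\Lambda'=\{k:\ k-1,k,k+1\notin\Lambda\}$. The probability that $j\in\Lambda$ and $k\in\Lambda'$ is $\frac1{16}$ if $|j-k|\ge2$, and is $0$ otherwise. Hence

$$
\sum_{|j-k|\ge2}A_{W_k}^*A_{V_j}=16\,\mathbb E\,\big[A_{W'}^*A_{V'}\big],
\qquad V'=\sum_{j\in\Lambda}V_j,\quad W'=\sum_{k\in\Lambda'}W_k .
$$

The potentials $V'$ and $W'$ are always $R$-separated, so (B) gives (3).

Next, $S_R(V)$ is the norm of the map $f\mapsto(A_{V_j}f)_j$. It is therefore also the norm of the adjoint map $(g_j)\mapsto\sum_jA_{V_j}^*g_j$. If $\sum_j\|g_j\|_2^2=1$, we expand

$$
\Big\|\sum_jA_{V_j}^*g_j\Big\|_2^2\le\sum_{j,k}\|A_{V_k}A_{V_j}^*\|\,\|g_j\|_2\|g_k\|_2 .
$$

By (A), the terms with $|j-k|<1+L/R$ contribute $\lesssim(L/R)\,R^2\|V\|_\infty^2$. In the remaining terms, $V_j$ and $V_k$ are $L$-separated. By (B), these terms contribute

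$$
\lesssim L^{-\alpha}\Big(\sum_j\|V_j\|_2\|g_j\|_2\Big)^2\le L^{-\alpha}\|V\|_2^2 .
$$

This proves (4). ∎

Taking $W=V$ and $L=R$, we obtain

$$
\|A_V\|^2\lesssim R^2\|V\|_\infty^2+R^{-\alpha}\|V\|_2^2
\qquad\text{for every }R>0. \tag{5}
$$

*Proof of Theorem 1.* Normalize $\|f\|_2=\|g\|_2=1$, and put $H=Ef\,\overline{Eg}$. Let $\lambda>0$, and let $X$ be a bounded subset of $\{|H|>\lambda\}$ of positive measure. Apply (2) and (5) with

$$
V=\mathbf 1_X\,\overline H/|H|,\qquad R=|X|^{1/(2+\alpha)}=|X|^{2/(n+3)} .
$$

Both terms on the right of (5) equal $R^2$, so

$$
\lambda|X|\le\int VH\le\|A_V\|\lesssim|X|^{2/(n+3)} .
$$

Thus $|X|\lesssim\lambda^{-q_0}$, and hence $|\{|H|>\lambda\}|\lesssim\lambda^{-q_0}$.

By Cauchy–Schwarz, $\|H\|_\infty\le M:=|K_1|^{1/2}|K_2|^{1/2}$, which is the case $q=\infty$. For $q_0<q<\infty$,

$$
\|H\|_q^q\lesssim q\int_0^M\lambda^{q-q_0-1}\,d\lambda=\frac{q\,M^{q-q_0}}{q-q_0}.
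$$

This proves Theorem 1. ∎

## 5. The endpoint: proof of Theorem 2

We use the following standard result [S, Ch. VII, §2].

**Cotlar–Stein lemma.** *If finitely many Hilbert space operators $B_k$ satisfy $\|B_k^*B_l\|\le\gamma(k-l)^2$ and $\|B_kB_l^*\|\le\gamma(k-l)^2$, with $\gamma\ge0$, then $\|\sum_kB_k\|\le\sum_{k\in\mathbb Z}\gamma(k)$.*

Let $n\ge2$, so that $\alpha\ge\frac12$. Call a potential $V$ a *$\rho$-atom* if

$$
\|V\|_\infty\le\rho^{-1},\qquad\|V\|_2^2\le\rho^\alpha .
$$

**Lemma 4.** *If $V$ is a $\rho$-atom, $W$ is a $\sigma$-atom and $\rho\le\sigma$, then*

$$
\|A_W^*A_V\|+\|A_WA_V^*\|\lesssim(\rho/\sigma)^{1/32}.
$$

*Proof.* By (5) with $R=\rho$, every $\rho$-atom gives an operator of norm $O(1)$. For any $R$ and any signs $\epsilon_j$, the function $\sum_j\epsilon_jV_j$ is again a $\rho$-atom. Averaging $\|\sum_j\epsilon_jA_{V_j}f\|_2^2$ over the signs shows that $S_R(V)\lesssim1$ for every $R$.

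Write $\sigma=\kappa^4\rho$, and choose $R=\sigma/\kappa$ and $L=\kappa^{1/2}\sigma$. By (4),

$$
S_R(W)^2\lesssim\kappa^{-1/2}+\kappa^{-\alpha/2}\lesssim\kappa^{-1/4}.
$$

By (3),

$$
\|A_W^*A_V\|\lesssim\kappa^{-1/8}+R^{-\alpha}(\rho\sigma)^{\alpha/2}
=\kappa^{-1/8}+\kappa^{-\alpha}\lesssim(\rho/\sigma)^{1/32}.
$$

The linear map $V\mapsto A_{\overline V}^*$ also satisfies (A) and (B). Applying the same argument to it bounds $A_WA_V^*$. ∎

Let $f,g,H$ be as in Section 4. Let $\lambda_k$ be the value at $2^k$ of the decreasing rearrangement of $|H|$, so that

$$
\|H\|_{L^{q_0,1}}\sim\sum_{k\in\mathbb Z}2^{k/q_0}\lambda_k .
$$

Fix a finite set of indices $k$ with $\lambda_k>0$. For each of them, $\{|H|>\lambda_k/2\}$ has measure greater than $2^k$. Proceeding in increasing order of $k$, we can therefore choose disjoint bounded sets $X_k\subset\{|H|>\lambda_k/2\}$ with $|X_k|=2^{k-1}$. Put

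$$
\rho_k=2^{k/(2+\alpha)},\qquad V^{(k)}=\rho_k^{-1}\,\mathbf 1_{X_k}\,\overline H/|H| .
$$

Then $V^{(k)}$ is a $\rho_k$-atom, and $2^k/\rho_k=2^{k/q_0}$. By (2), Lemma 4 and the Cotlar–Stein lemma,

$$
\frac14\sum_k2^{k/q_0}\lambda_k\le\sum_k\int V^{(k)}H\le\Big\|\sum_kA_{V^{(k)}}\Big\|\lesssim1 .
$$

The bound does not depend on the finite set of indices. This proves Theorem 2. ∎

## 6. General surfaces: proof of Theorem 3

Sections 4 and 5 used only the boundedness of $H$ and the existence of a linear map $V\mapsto A_V$ satisfying (2), (A) and (B). It therefore suffices to construct such a map for $H=E_1f\,\overline{E_2g}$. In place of Lemma 1 we use the following result of [H]; see also [S, Ch. IX, §1].

**Hörmander's $L^2$ estimate.** *Let $\chi\in C_c^\infty(\mathbb R^N\times\mathbb R^N)$. Let $\Phi(z,z')$ be smooth and real near $\operatorname{supp}\chi$, with $\det\partial_z\partial_{z'}\Phi\ne0$ there. Then the operator with kernel $e(\rho\Phi)\chi$ has norm $O(\rho^{-N/2})$ on $L^2(\mathbb R^N)$ for $\rho>0$. The constant is locally uniform when $\Phi$ and $\chi$ depend smoothly on a parameter and the supports stay in a fixed compact set.*

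The hypothesis of Theorem 3 says that

$$
\det\begin{pmatrix}0&w^T\\ w&D^2h_j(\xi_j)\end{pmatrix}\ne0,\qquad j=1,2 .
$$

Cut $K_1$ and $K_2$ into finitely many small pieces. By continuity and compactness, we may then assume that they have open neighbourhoods $\Omega_1,\Omega_2$ such that, for $j=1,2$,

$$
\det\begin{pmatrix}0&w^T\\ w'&D^2h_j(\xi)\end{pmatrix}\ne0
\quad\text{for }\xi\in\Omega_j,\ \ w,w'\in\nabla h_2(\Omega_2)-\nabla h_1(\Omega_1). \tag{6}
$$

Choose real $\chi_j\in C_c^\infty(\Omega_j)$ equal to $1$ on $K_j$, and define $A_V$ by

$$
\langle A_Vf,g\rangle=\int V\,E_1(\chi_1f)\,\overline{E_2(\chi_2g)}\,dt\,dx .
$$

Then (2) is immediate, and (A) follows from Plancherel at each fixed time. Taking adjoints conjugates $V$ and exchanges the two surfaces. So for (B) it suffices to bound $A_W^*A_V$.

**Two intervals.** Suppose first that $V$ and $W$ are supported in time intervals of length $\rho$ whose distance lies between $\rho$ and $2\rho$. A common time translation multiplies $A_V$ and $A_W$ on each side by the same unitary operators. Exchanging $V$ and $W$ if necessary, we may therefore assume that $V$ is supported in $0\le t\le\rho$ and $W$ in $2\rho\le s\le4\rho$.

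For $f,g\in C_c^\infty$, the substitution $\eta=p+a+b$ of Lemma 2 gives

$$
\langle A_Vf,A_Wg\rangle=\int\!\!\int e(\Phi_p)\,\theta_p(a,b)\,F_p(t,a)\overline{G_p(s,b)}\,dt\,da\,ds\,db\,dp,
$$

where now

$$
\begin{aligned}
F_p(t,a)&=\hat V(t,a)\overline{g(p+a)},\qquad G_p(s,b)=\hat W(s,b)\overline{f(p+b)},\\
\theta_p(a,b)&=\chi_2(p+a+b)^2\,\chi_1(p+a)\,\chi_1(p+b),\\
\Phi_p&=(t-s)\,h_2(p+a+b)-t\,h_1(p+b)+s\,h_1(p+a).
\end{aligned}
$$

The amplitude $\theta_p(a,b)$ is smooth and compactly supported in $(p,a,b)$. The mixed Hessian of the phase is

$$
\partial_{(t,a)}\partial_{(s,b)}\Phi_p=
\begin{pmatrix}0&w^T\\ -w'&(t-s)D^2h_2(\eta)\end{pmatrix},
$$

with $w=\nabla h_2(\eta)-\nabla h_1(p+b)$ and $w'=\nabla h_2(\eta)-\nabla h_1(p+a)$. Its determinant is $-(t-s)^{n-1}$ times a determinant of the form (6), so it is nonzero for $t\ne s$.

Replace $(t,s)$ by $(\rho t,\rho s)$, which turns the phase into $\rho\Phi_p$. Insert fixed smooth cutoffs in $t$ and $s$ that have disjoint compact supports and equal $1$ on $[0,1]$ and $[2,4]$ respectively. The Jacobian is $\rho^2$, and each $L^2$ norm acquires a factor $\rho^{-1/2}$. Hörmander's estimate with $N=n+1$ therefore bounds the inner integral by

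$$
C\rho^{1-(n+1)/2}\|F_p\|_2\|G_p\|_2,
$$

uniformly in $p$. Cauchy–Schwarz in $p$ gives

$$
\|A_W^*A_V\|\lesssim\rho^{-\alpha}\|V\|_2\|W\|_2. \tag{7}
$$

**The general case.** Let $V$ and $W$ be $R$-separated. The Whitney decomposition partitions $\{t\ne s\}$ into products $I\times J$ of dyadic intervals of a common length $\rho$, with $\rho\le\operatorname{dist}(I,J)\le2\rho$. Each interval has at most three partners.

The expression $\langle A_Vf,A_Wg\rangle$ is an integral over $(t,s)$, and only products with $\rho\ge R/4$ contribute to it. By (7) and Cauchy–Schwarz over the pairs of each length,

$$
\|A_W^*A_V\|\lesssim\sum_{\substack{\rho\ge R/4\\ \rho\text{ dyadic}}}\rho^{-\alpha}\|V\|_2\|W\|_2
\lesssim R^{-\alpha}\|V\|_2\|W\|_2,
$$

because $\alpha>0$. This proves (B), and with it Theorem 3. ∎
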